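\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\sep}{sep}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{A coarse geometric characterization of conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Ahlfors regular conformal dimension $Q$ of the boundary of a hyperbolic group can be read off from the finite subgraphs of its Cayley graph. More precisely, the critical exponent of the Poincar\'e profiles of Hume, Mackay and Tessera equals $\max\{1,Q\}$. We prove this for every visual hyperbolic graph of bounded degree with uniformly perfect boundary. It follows that conformal dimension is monotone under coarse embeddings of hyperbolic groups, and in particular under passing to hyperbolic subgroups, however distorted. We also obtain optimal bounds for the growth exponents of the subcritical profiles. For instance, if $Q>1$, the separation profile lies between $r^{(Q-1)/(2Q-1)-\eps}$ and $r^{(Q-1)/Q+\eps}$ for every $\eps>0$.
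\end{abstract}

\maketitle

\section{Introduction}

Conformal dimension, introduced by Pansu \cite{Pansu89}, is one of the main links between analysis on metric spaces and geometric group theory. Its Ahlfors regular version $\Cdim Z$ is the infimum of the dimensions of the Ahlfors regular spaces quasisymmetric to $Z$. Applied to the boundary of a hyperbolic group, it gives a quasi-isometry invariant that plays a role in $\ell^p$-cohomology, in Cannon's conjecture, and in the theory of splittings (see for instance \cite{BP,BonkKleiner,BourdonKleiner,CM}). The monograph \cite{MT} gives an account of the subject.

A quasi-isometric embedding of hyperbolic groups induces a quasisymmetric embedding of their boundaries, so conformal dimension is monotone under such maps. The inclusion of a subgroup, however, is in general only a coarse embedding. The induced boundary map may then be a space-filling curve \cite{CT}, or may fail to exist \cite{BR}. One would therefore like to describe conformal dimension in terms that survive coarse embeddings and make no reference to the boundary.

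The natural candidates are the Poincar\'e profiles of Hume, Mackay and Tessera \cite{HMT20}. Informally, the profile $\Lambda^p_X(r)$ of a graph $X$ records the best $\ell^p$-Poincar\'e inequality on a subgraph with at most $r$ vertices. For $p=1$ it is equivalent to the separation profile $\sep_X$ of Benjamini, Schramm and Tim\'ar \cite{BST}. The profiles are monotone under regular maps, a class that contains the coarse embeddings. The binary tree has profile $r^{1-1/p}$, and the \emph{critical exponent} of $X$ is
$$
p_\Lambda(X):=\inf\{p\ge1:\ \Lambda_X^p(r)\lesssim r^{1-1/p}\}.
$$

Hume, Mackay and Tessera bounded $p_\Lambda$ from above in terms of conformal dimension, and showed that the two agree for rank one symmetric spaces and Bourdon's buildings \cite{HMT20,HMT22}. Their lower bounds use a Poincar\'e inequality on the boundary, and leave open whether the two numbers agree in general. The closest work on this problem that we know of is by Hume and Mackay \cite{HM25}. Using lower bounds for the profiles of round trees, they proved equality for hyperbolic cones over products $K\times[0,1]$ and for Heintze groups $\R^n\rtimes_A\R$ with $A$ diagonalizable. In a related direction, Pansu \cite{Pansu21} showed that, for a coarse embedding of hyperbolic groups, the critical exponent of the $\ell^p$-cohomology of the source is at most the conformal dimension of the target. That exponent can be strictly smaller than the conformal dimension of the source \cite{BP}.

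Our first main result settles the problem. Call a graph \emph{admissible} if it is connected, of bounded degree, visual and Gromov hyperbolic, and its boundary is uniformly perfect and has more than one point. Cayley graphs of non-elementary hyperbolic groups are admissible. Up to quasi-isometry, so are all Heintze groups and the hyperbolic cones over all compact Ahlfors regular spaces.

\begin{theorem}\label{thmA}
Let $X$ be an admissible graph and $Q=\Cdim\partial X$. Then
$$
p_\Lambda(X)=\max\{1,Q\}.
$$
\end{theorem}

We do not assume that the conformal dimension is attained, or that the boundary is self-similar, supports a Poincar\'e inequality, or contains a product. The theorem has a quantitative counterpart. For $1\le p<Q$, set
$$
\alpha(p,Q):=\frac{p(Q-1)}{pQ+Q-p}=1-\frac1{1+p-p/Q},
$$
and note that $\alpha(p,Q)>1-1/p$.

\begin{theorem}\label{thmB}
Let $X$ and $Q$ be as in Theorem~\ref{thmA}, and let $1\le p<Q$. For every $\eps>0$ there is $C\geq1$ such that, for all $r\ge2$,
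$$
C^{-1}r^{\alpha(p,Q)-\eps}\le\Lambda^p_X(r)\le Cr^{1-1/Q+\eps}.
$$
\end{theorem}

The new part of both theorems is the lower bound. The upper bounds go back to \cite{HMT20,HMT22}, and we include a short proof for completeness. Neither exponent in Theorem~\ref{thmB} can be improved for the class of admissible graphs. The upper one is attained by rank one symmetric spaces and Bourdon's buildings \cite{HMT20}, and we show in Theorem~\ref{thm:example} that the lower one is attained for every $Q>1$.

The two theorems have the following consequences for groups.

\begin{corollary}\label{corC}
Let $G$ and $H$ be non-elementary hyperbolic groups.
\begin{enumerate}
\item[(i)] If there is a regular map $H\to G$, in particular if $H$ coarsely embeds into $G$ or is a subgroup of $G$, then $\Cdim\partial H\le\Cdim\partial G$.
\item[(ii)] If $\Cdim\partial G\le1$, then $\sep_G(r)\lesssim r^\eps$ for every $\eps>0$. Otherwise, $\sep_G(r)\gtrsim r^\eps$ for some $\eps>0$.
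\end{enumerate}
\end{corollary}

Part (ii) complements the work of Lazarovich and Le Coz \cite{LL} on hyperbolic groups with logarithmic separation profile.

One step of our proof has a parallel in the characterization of supercritical Sobolev spaces by Alvarado and Chrontsios-Garitsis \cite{ACG}. They replace the Sobolev energy by $p$-sums over packings by balls of a single radius. Patching local objects over such a packing costs only a bounded overlap, which gives estimates independent of the scale. Packings with unequal radii are then controlled after an arbitrarily small loss in the exponent, a loss caused by nested balls. A similar pattern appears here for curve families in place of maps. By a theorem of Carrasco Piaggio \cite{CP}, conformal dimension is determined by sums over packings of a single radius, whereas a subgraph of $X$ corresponds to balls of many radii. Lemma~\ref{le:frostman} passes from the former to the latter with a small loss in the exponent. For $1<q<Q$, it produces a random discrete curve whose hitting probabilities are summable to the power $q/(q-1)$ over all locations and all scales at once.

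The rest of the proof turns this random curve into a subgraph. A stopping time, in the spirit of Kaufman \cite{Kaufman}, moves the curve into a part of $X$ of controlled size. We then join two balls of a fixed radius with a weight that measures how often the curve visits both. This weighted graph contains a large expander, and random walks on the expander let us map a hypercube into $X$ with small congestion. The image, with binary trees attached, is the required subgraph.

Section~2 recalls Poincar\'e profiles, hyperbolic fillings and combinatorial modulus. Section~3 contains the construction just described and the proof of Theorem~\ref{thmA}. In Section~4 we deduce Theorem~\ref{thmB} and Corollary~\ref{corC}, and in Section~5 we show that the exponent $\alpha(p,Q)$ is optimal.

\section{Background}

We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on the spaces and exponents under consideration. The cardinality of a set $E$ is $|E|$, its indicator function is $\chi_E$, and $q'=q/(q-1)$.

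A metric space $(Z,d)$ is \emph{doubling} if every ball is covered by a bounded number of balls of half the radius. It is \emph{uniformly perfect} if there is $K_0>1$ such that $B(x,t)\setminus B(x,t/K_0)\ne\emptyset$ whenever $B(x,t)\neq Z$. It is \emph{Ahlfors $s$-regular}, for $s>0$, if it carries a Borel measure that gives every ball of radius $t\le\diam Z$ a mass comparable to $t^s$. The compact spaces with more than one point that are quasisymmetric to an Ahlfors regular space are exactly the doubling, uniformly perfect ones \cite{Heinonen}.

A hyperbolic graph is \emph{visual} if every vertex lies within bounded distance of a geodesic ray from a fixed base vertex. Its boundary carries a visual metric, and is compact and doubling when the degree is bounded \cite{BS}.

\subsection{Poincar\'e profiles}
We identify a set of vertices with the subgraph it induces. For a finite graph $\Gamma$ and $f\colon\Gamma\to\R$, let $f_\Gamma$ be the mean of $f$, and let $|\nabla f|(x)$ be the maximum of $|f(x)-f(y)|$ over the neighbors $y$ of $x$ in $\Gamma$. Norms are taken with respect to counting measure.

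\begin{definition}[\cite{HMT20}]
For $1\le p<\infty$, the \emph{$p$-Poincar\'e profile} of a graph $X$ is
$$
\Lambda^p_X(r):=\sup_{\Gamma\subset X,\ |\Gamma|\le r}|\Gamma|\,h^p(\Gamma),
\qquad\text{where}\qquad
h^p(\Gamma):=\inf_{f\text{ nonconstant}}\frac{\|\nabla f\|_p}{\|f-f_\Gamma\|_p},
$$
with $h^p(\Gamma):=0$ if $|\Gamma|\le1$.
\end{definition}

A map $X\to Y$ between graphs of bounded degree is \emph{regular} if it is Lipschitz and its fibers have bounded cardinality. By \cite{HMT20}, if such a map exists, then for each $p$ there is $C$ with
\begin{equation}\label{eq:monotone}
\Lambda^p_X(r)\le C\Lambda^p_Y(Cr+C)+C\qquad\text{for all }r.
\end{equation}
Moreover, $\Lambda^1_X$ and $\sep_X$ bound each other in the sense of \eqref{eq:monotone}.

We need two elementary Poincar\'e inequalities.

\begin{lemma}\label{le:models}
Let $1\le p<\infty$.
\begin{enumerate}
\item[(i)] If $T$ is a finite complete binary tree with root $x$ and $f\colon T\to\R$, then $\sum_{y\in T}|f(y)-f(x)|^p\lesssim|T|\,\|\nabla f\|_p^p$.
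\item[(ii)] If $\phi\colon\{0,1\}^D\to\R$ has mean $\bar\phi$, then
$$
\sum_\xi|\phi(\xi)-\bar\phi|^p\le2D^{p-1}\sum_{\{\xi,\xi'\}}|\phi(\xi)-\phi(\xi')|^p,
$$
where the last sum runs over the edges of the hypercube.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $x,y_1,y_2,\dots,y$ be the path from $x$ to $y$. Since $\sum j^{-2}\le2$,
$$
|f(y)-f(x)|^p\le2^p\sum_j j^{2p}|\nabla f|(y_j)^p.
$$
A vertex of depth $j$ lies on at most $2^{-j}|T|$ of these paths, and $j^{2p}2^{-j}$ is bounded.

For (ii), Jensen's inequality bounds the left side by the average over $\zeta$ of $\sum_\xi|\phi(\xi)-\phi(\xi+\zeta)|^p$, with addition modulo $2$. Change one coordinate at a time and apply H\"older's inequality.
\end{proof}

\subsection{Hyperbolic fillings and combinatorial modulus}
Let $Z$ be compact, doubling and uniformly perfect, with $\diam Z=1/2$. Fix a power of two $a\ge2048$, sufficiently large in terms of $Z$, and set $t_n=a^{-n}$. Choose nested maximal $t_n$-separated sets $V_n\subset Z$, $n\ge0$. The \emph{filling} of $Z$ is the graph whose vertex set is the disjoint union of the levels $V_n$, with the following edges. Distinct $x,y\in V_n$ are adjacent if $B(x,32t_n)\cap B(y,32t_n)\ne\emptyset$. Vertices $x\in V_n$ and $y\in V_{n+1}$ are adjacent if $B(x,t_n)\cap B(y,t_{n+1})\neq\emptyset$. Unless stated otherwise, distances, balls and diameters refer to the metric of $Z$.

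The filling is an admissible graph with boundary quasisymmetric to $Z$ (see \cite{BP,BBS}). Admissible graphs with quasisymmetric boundaries are quasi-isometric (see \cite{BS} and \cite[Ch.~7]{BuS}). By \eqref{eq:monotone}, when proving power bounds for the profiles of an admissible graph $X$, \emph{we may replace $X$ by the filling of any Ahlfors regular space quasisymmetric to $\partial X$.} If $Z$ is Ahlfors $s$-regular, then
\begin{equation}\label{eq:count}
|V_n\cap B(x,R)|\lesssim(R/t_n)^s\qquad\text{for }R\ge t_n/4.
\end{equation}

Assign to each $y\in V_{n+1}$ a nearest point of $V_n$ as its \emph{parent}. This defines ancestors and descendants, and we count each vertex among its own ancestors and descendants. A vertex is adjacent to its parent, and lies at distance less than $2t_j$ from its ancestor in $V_j$. Adjacent vertices of $V_n$ lie at distance less than $64t_n$, so their ancestors in any given level are equal or adjacent.

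Every $x\in V_n$ has at least two children. One is the point $x$ itself. For another, take $y\in Z$ with $t_n/(5K_0)\le d(x,y)<t_n/5$ and a point of $V_{n+1}$ within $t_{n+1}$ of $y$; here we use $a>5K_0$. Hence every vertex is the root of complete binary trees of all depths, made of its descendants. Such trees with distinct roots in one level are disjoint.

A \emph{chain} is a connected set of vertices in a single level. For $\rho\colon V_n\to[0,\infty)$ and a chain $\gamma\subset V_n$, write $\rho(\gamma)=\sum_{y\in\gamma}\rho(y)$. The \emph{$q$-modulus} of a family $\CC$ of chains in $V_n$ is
$$
\Mod_q\CC:=\min\Big\{\sum_{y\in V_n}\rho(y)^q:\ \rho(\gamma)\ge1\text{ for all }\gamma\in\CC\Big\}.
$$
The following result is due to Carrasco Piaggio \cite{CP}, and independently to Keith and Kleiner in unpublished work; see also \cite{Murugan}.

\begin{theorem}\label{thm:CP}
For $x\in V_n$, let $\CC'(x,k)$ be the family of paths in $V_{n+k}$ from $B(x,t_n)$ to $Z\setminus B(x,2t_n)$. Then
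$$
\Cdim Z=\inf\Big\{q>0:\ \liminf_{k\to\infty}\,\sup_{n\ge0,\ x\in V_n}\Mod_q\CC'(x,k)=0\Big\}.
$$
\end{theorem}

Slightly different families suit us better. For $v\in V_n$ and $k\ge0$, let $\CC(v,k)$ consist of the chains $\gamma\subset V_{n+k}$ that contain a descendant of $v$ and satisfy $t_n\le\diam\gamma\le65t_n$. These chains lie in $B(v,67t_n)$, so a minimizer for their modulus vanishes outside this ball. Set
$$
M_q(k):=\sup_v\Mod_q\CC(v,k),
$$
which is finite by the doubling property. Growing a chain one vertex at a time shows the following.
\begin{equation}\label{eq:subchain}
\parbox{0.82\textwidth}{If $v\in V_n$, then every chain in $V_{n+k}$ that contains a descendant of $v$ and has diameter at least $t_n$ contains a member of $\CC(v,k)$.}
\end{equation}
In particular, every path in $\CC'(x,k)$ contains a member of $\CC(v,k)$ for one of the boundedly many $v\in V_n\cap B(x,3t_n)$. Since modulus is subadditive, Theorem~\ref{thm:CP} gives
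\begin{equation}\label{eq:positive}
\liminf_{k\to\infty}M_q(k)>0\qquad\text{for }0<q<\Cdim Z.
\end{equation}

\section{Proof of characterization of conformal dimension}

In this section $Z$ is a compact Ahlfors $s$-regular space of diameter $1/2$, $X$ is its filling, and $Q=\Cdim Z\le s$. We begin with the upper bound, following the approach of \cite{HMT20,HMT22}. The first lemma is used again in Section~5.

\begin{lemma}\label{le:ball}
Suppose that no closed ball $\overline B(o,3R)$ in a metric space contains more than $N_0$ points at mutual distances greater than $R/2$. Let $\Gamma$ be a subset with $r>2N_0$ points. Then there are $o\in\Gamma$ and $R>0$ such that
$$
|\Gamma\cap\overline B(o,R)|\ge\frac r{2N_0}\qquad\text{and}\qquad|\Gamma\cap\overline B(o,3R)|\le\frac r2.
$$
\end{lemma}

\begin{proof}
Choose $o\in\Gamma$ and $R$ satisfying the first inequality, with $R$ minimal. Then $R>0$. The set $\Gamma\cap\overline B(o,3R)$ is covered by at most $N_0$ closed balls of radius $R/2$ centered in $\Gamma$, and each contains fewer than $r/(2N_0)$ points of $\Gamma$.
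\end{proof}

\begin{lemma}\label{le:upper}
If $1\le p\le p_1<\infty$ and $p_1>s$, then $\Lambda^p_X(r)\lesssim r^{1-1/p_1}$.
\end{lemma}

\begin{proof}
Regard $x\in V_n$ as the point $(x,t_n)$ of the doubling space $Z\times\R$, with the maximum metric $\varrho$. Let $\Gamma\subset X$ have $r$ vertices. Since $h^p(\Gamma)\lesssim1$, we may assume that $r$ is large. Take $o\in V_{n_0}$ and $R$ from Lemma~\ref{le:ball}. All other vertices are at $\varrho$-distance at least $t_{n_0}/2$ from $o$, so $t_{n_0}\le2R$. Define
$$
f:=\max\{0,\min\{1,2-\varrho(\cdot,o)/R\}\}.
$$
This function takes each of the values $0$ and $1$ on a fixed proportion of $\Gamma$, so $\|f-f_\Gamma\|_p\gtrsim r^{1/p}$.

An edge on which $f$ is nonconstant has an endpoint within $\varrho$-distance $2R$ of $o$. If that endpoint lies in $V_n$, then $t_n\le4R$, and $f$ changes by at most $Ct_n/R$ along the edge. By \eqref{eq:count},
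$$
\|\nabla f\|_{p_1}^{p_1}\lesssim\sum_{t_n\le4R}(t_n/R)^{p_1-s}\lesssim1.
$$
H\"older's inequality gives $\|\nabla f\|_p\lesssim r^{1/p-1/p_1}$, and hence $h^p(\Gamma)\lesssim r^{-1/p_1}$.
\end{proof}

We turn to the lower bound. The next lemma is the passage from one radius to all radii. Within a single level, the patching in its proof is the one behind the submultiplicativity of modulus \cite{BourdonKleiner,CP}. The additional point is to limit the overlap between different levels. A different comparison of single-scale and multi-scale moduli appears in \cite{EB}.

\begin{lemma}\label{le:frostman}
Let $1<q<Q$. There is $C_1$ such that, for arbitrarily large $k$, there are $n\geq0$, $v\in V_n$ and a random chain $\gamma\in\CC(v,k)$ satisfying
$$
\sum_{j=1}^k\sum_{u\in V_{n+j}}w(u)^{q'}\le C_1,
\qquad\text{where}\quad
w(u):=\PP(\gamma\text{ contains a descendant of }u).
$$
\end{lemma}

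\begin{proof}
Fix $q_1\in(q,Q)$. There are arbitrarily large $k$ with $0<\max_{j\le k}M_{q_1}(j)\lesssim M_{q_1}(k)$. Indeed, if $M_{q_1}$ is bounded, this follows from \eqref{eq:positive}; otherwise, take the $k$ at which $M_{q_1}$ reaches a new maximum. For such $k$, choose $v\in V_n$ so that $M:=\Mod_{q_1}\CC(v,k)\ge M_{q_1}(k)/2$. By the definition of modulus,
$$
\max_{\rho\ge0,\ \|\rho\|_{q_1}\le1}\ \min_{\gamma\in\CC(v,k)}\rho(\gamma)=M^{-1/q_1}.
$$
The minimax theorem gives a probability measure on the finite set $\CC(v,k)$ with
\begin{equation}\label{eq:dual}
\EE\rho(\gamma)\le M^{-1/q_1}\|\rho\|_{q_1}\qquad\text{for all }\rho\colon V_{n+k}\to[0,\infty).
\end{equation}

Let $E$ be a nonempty set of vertices in the levels $n+1,\dots,n+k$. We claim that
\begin{equation}\label{eq:weak}
\sum_{u\in E}w(u)\lesssim|E|^{1/q_1}\log(2|E|).
\end{equation}
For $B\subset Z$, let $N(B)$ be the number of vertices of $E$ whose underlying point lies in $B$. Fix $u\in E\cap V_{n+j}$, and set $t=t_{n+j}$ and $B_u=B(u,800t)$. The two annuli
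$$
\{x\in Z:\ (\lambda-100)t\le d(x,u)<(\lambda+200)t\},\qquad\lambda\in\{200,600\},
$$
are disjoint subsets of $B_u$. Choose $\lambda$ so that the corresponding annulus $A_u$ satisfies $N(A_u)\le N(B_u)/2$. For $z\in V_{n+j}$, let $\rho_z$ be a minimizer for $\Mod_{q_1}\CC(z,k-j)$. Let $\sigma_u$ be the sum of the $\rho_z$ over the boundedly many $z\in V_{n+j}$ with
$$
(\lambda-2)t\le d(z,u)\le(\lambda+66)t.
$$
Then $\|\sigma_u\|_{q_1}^{q_1}\lesssim M_{q_1}(k-j)\lesssim M$, and
\begin{equation}\label{eq:support}
\sigma_u(x)\neq0\quad\Longrightarrow\quad(\lambda-69)t\le d(x,u)\le(\lambda+133)t.
\end{equation}

Suppose that $\gamma\in\CC(v,k)$ contains a descendant of $u$. Then $\gamma$ has a vertex within $2t$ of $u$, and a vertex at distance at least $t_n/2>600t$ from $u$. Being connected, it has a vertex $y$ with $\lambda t\le d(y,u)<(\lambda+64)t$. The ancestor $z\in V_{n+j}$ of $y$ appears in the sum defining $\sigma_u$, so \eqref{eq:subchain} gives $\sigma_u(\gamma)\ge\rho_z(\gamma)\ge1$. Therefore
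\begin{equation}\label{eq:wsigma}
w(u)\le\EE\sigma_u(\gamma).
\end{equation}

Next we bound the overlap of the functions $\sigma_u$. Suppose that $\sigma_u(x)\ne0$ and $\sigma_{\tilde u}(x)\ne0$, where $\tilde u\in E$ lies in a deeper level than $u$. By \eqref{eq:support},
$$
B_{\tilde u}\subset B(x,1600t/a)\subset B(x,t)\subset A_u,
$$
and so $1\le N(B_{\tilde u})\le N(B_u)/2$. Thus, for fixed $x$, the vertices $u\in E$ with $\sigma_u(x)\ne0$ occupy at most $1+\log_2|E|$ levels. Each level contains boundedly many of them, by the doubling property. It follows that
$$
\Big\|\sum_{u\in E}\sigma_u\Big\|_{q_1}\lesssim\log(2|E|)\,(M|E|)^{1/q_1}.
$$
Together with \eqref{eq:dual} and \eqref{eq:wsigma}, this proves \eqref{eq:weak}.

By \eqref{eq:weak}, the $h$-th largest of the numbers $w(u)$ is at most $Ch^{-1/q_1'}\log(2h)$. Since $q'>q_1'$, the $q'$-th powers of these bounds are summable.
\end{proof}

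From here through the proof of Theorem~\ref{thm:lower}, assume that
\begin{equation}\label{eq:exponents}
1\le p<Q,\qquad\frac{p+Q}2\le q<Q,\qquad\delta:=s-q\le\frac12.
\end{equation}
For a large integer $i$, set
$$
l:=\Big\lceil\frac{iq}{q-p}\Big\rceil,\qquad m:=a^i,\qquad L:=a^l.
$$
Then $l>i$ and
\begin{equation}\label{eq:L}
m^{q/(q-p)}\le L\le a\,m^{q/(q-p)}.
\end{equation}
We write $A\lessapprox B$ if $A\le Cm^{C_0\delta}B$, where $C$ is independent of $i$ and \emph{$C_0$ depends only on $p$ and $Q$}. For instance, $i\lessapprox1$ because $\delta>0$, and $L^\delta\lessapprox1$ by \eqref{eq:exponents} and \eqref{eq:L}.

We now use the random chain to connect pairs of vertices of one level by small sets that rarely pass through any given vertex.

\begin{lemma}\label{le:links}
There are sets of vertices $H\subset F$, with $H$ contained in one level, $|H|\lesssim m^s$ and $|F|\lesssim L^s$, and a random quadruple $(u,u',G,b)$ with the following properties. Here $G\subset F$, $u,u'\in G\cap H$, and $b\colon F\to[0,\infty)$ vanishes outside $G$.
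\begin{enumerate}
\item[(i)] The function $c(x,x'):=\PP(u=x,\,u'=x')$ is symmetric, and
$$
c(x,x')\lesssim m^{-q-1},\qquad\sum_{x'\in H}c(x,x')\lesssim m^{-q}.
$$
\item[(ii)] We have $|G|\lessapprox L$, and $(\osc_Gf)^p\lessapprox\sum_Gb\,|\nabla f|^p$ for every function $f$ on a finite subgraph containing $G$.
\item[(iii)] For all $z\in F$, we have $b(z)\le2L^{p-1}$ and $\EE b(z)\lesssim m^{-q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_1$ be as in Lemma~\ref{le:frostman}. Fix $A\geq1$ with $C_1A^{1-q'}\le1/1056$, and set $\eta=AL^{1-q}$. Apply that lemma with $k>\max\{l,C_1\eta^{-q'}\}$, and write $\pi_jy$ for the ancestor of $y$ in $V_{n+j}$.

Let $W$ be the set of vertices $z$ in the levels $n+1,\dots,n+k$ with $w(z)>\eta$. Then $|W|\le C_1\eta^{-q'}\lesssim L^q$. Passing to a parent does not decrease $w$, and $|W|<k$, so $W\cap V_{n+k}=\emptyset$. Set $H=V_{n+i}\cap B(v,69t_n)$. Let $F$ consist of the sets $V_{n+j}\cap B(v,69t_n)$ for $i\le j\le l$, together with all vertices within graph distance $2$ of $W$. The bounds on $|H|$ and $|F|$ follow from \eqref{eq:count}.

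We first move $\gamma$ into $F$. For $y\in\gamma$, let $j(y)$ be the least $j\ge l$ with $\pi_jy\notin W$, and put $\hat y=\pi_{j(y)}y$. If $y,y'\in\gamma$ are adjacent and $j(y)\le j(y')$, join $\hat y$ to $\hat y'$ by the path
$$
\pi_{j(y)}y,\ \pi_{j(y)+1}y,\ \dots,\ \pi_{j(y')}y,\ \pi_{j(y')}y',
$$
whose last two vertices may coincide. This path avoids $W$. It also lies in $F$, since a vertex of the path in level $n+j$ with $j>l$ is within graph distance $2$ of $\pi_{j-1}y'\in W$. The union $\hat\gamma$ of these paths is a connected subset of $F\setminus W$. It contains every $\hat y$ and consists of ancestors of vertices of $\gamma$. Hence
\begin{equation}\label{eq:stopped}
\PP(z\in\hat\gamma)\le\eta\quad\text{for all }z,\qquad\EE|\hat\gamma|\le\eta|F|\lesssim L^{1+\delta}.
\end{equation}

Next we select the endpoints. For $j\in\{i,l\}$, call $z\in V_{n+j}$ \emph{heavy} if $w(z)>Aa^{-(q-1)j}$. Let $Y(\gamma)$ be the sum of $a^{-j}$ over all heavy $z\in\pi_j\gamma$ and $j\in\{i,l\}$. Since $(q-1)(q'-1)=1$, a heavy $z\in V_{n+j}$ satisfies $a^{-j}w(z)\le A^{1-q'}w(z)^{q'}$. Thus
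\begin{equation}\label{eq:Y}
\EE Y(\gamma)\le C_1A^{1-q'}\le1/1056.
\end{equation}
Among the vertices of $\gamma$ with no heavy ancestor, choose a maximal subset $E(\gamma)$ on which $\pi_i$ is injective.

Choose $y_0\in\gamma$ at distance at least $t_n$ from some other vertex of $\gamma$. Since $\gamma$ is connected, each number in $[0,t_n]$ is within $64t_{n+k}$ of $d(y_0,y)$ for some $y\in\gamma$. It is then within $66t_{n+j}$ of $d(y_0,\pi_jy)$ for both $j=i$ and $j=l$. Moreover, either $y$ has a heavy ancestor or $\pi_iy\in\pi_iE(\gamma)$. Comparing lengths gives
$$
1\le132\big(Y(\gamma)+|E(\gamma)|/m\big).
$$
By \eqref{eq:stopped}, \eqref{eq:Y} and Markov's inequality, the event
$$
Y(\gamma)\le1/264\quad\text{and}\quad|\hat\gamma|\le4\eta|F|
$$
has probability at least $1/2$. On this event, $|E(\gamma)|\ge m/264$.

Condition $\gamma$ on this event, which at most doubles probabilities. Given $\gamma$, choose $y,y'\in E(\gamma)$ uniformly and independently. Let $U=\{\pi_jy,\pi_jy':i\le j\le l\}$, and define
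$$
u=\pi_iy,\qquad u'=\pi_iy',\qquad G=U\cup\hat\gamma,\qquad b=\chi_U+L^{p-1}\chi_{\hat\gamma}.
$$

No vertex of $\pi_iE(\gamma)$ is heavy, so a given $x$ belongs to this set with probability at most $2Am^{1-q}$. Since $|E(\gamma)|\ge m/264$, this proves (i).

The vertices $\pi_ly$ and $\pi_ly'$ are not heavy, so they equal $\hat y$ and $\hat y'$. Thus $G$ is connected, and $\osc_Gf\le\sum_U|\nabla f|+\sum_{\hat\gamma}|\nabla f|$. Since $|U|\lessapprox1$ and $|\hat\gamma|\lessapprox L$, H\"older's inequality gives (ii).

Finally, $z\in U$ implies $\pi_iz\in\{u,u'\}$. By (i), \eqref{eq:stopped} and \eqref{eq:L},
$$
\EE b(z)\lesssim m^{-q}+L^{p-1}\eta\lesssim m^{-q}+L^{p-q}\lesssim m^{-q},
$$
which proves (iii).
\end{proof}

The weighted graph $(H,c)$ may be disconnected. In the next lemma we pass to a part of it on which the random walk mixes rapidly, and concatenate the sets $G$ along the walk. Extracting an expander from a dense graph is a standard device (see \cite{KS}), and so is routing along random walks in an expander (see \cite{BFU}).

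\begin{lemma}\label{le:routes}
For large $i$, there are $S\subset H$, a probability measure $\nu$ on $S$, and for each $x\in S$ a random \emph{route from $x$} with the properties below. A route consists of a set $R\subset F$ containing $x$, an endpoint in $R\cap S$, and a function $b_R\colon F\to[0,\infty)$ that vanishes outside $R$ and satisfies $b_R(x)\ge1$.
\begin{enumerate}
\item[(i)] We have $|R|\lessapprox L$, and $(\osc_Rf)^p\lessapprox\sum_Rb_R|\nabla f|^p$ for every function $f$ on a finite subgraph containing $R$.
\item[(ii)] If $\beta_x(z)$ is the expectation of $b_R(z)$ for the route from $x$, then
$$
b_R(z)\lessapprox L^{p-1},\qquad\beta_x(z)\lessapprox1,\qquad\sum_{x\in S}\nu(x)\beta_x(z)\lessapprox\frac1m.
$$
\item[(iii)] The law of the endpoint is within $(mL^p)^{-2}$ of $\nu$ in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
For $T,T'\subset H$, let $c(T,T')$ be the sum of $c$ over $T\times T'$, so that $c(H,H)=1$. Set $\tau=1/i$, and choose a nonempty $S\subset H$ maximizing $c(S,S)/|S|^{1+\tau}$. Since $|H|\lesssim m^s=a^{is}$,
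$$
c(S,S)/|S|\ge|H|^{-1-\tau}\gtrsim m^{-s}.
$$
Lemma~\ref{le:links}(i) gives $c(S,S)\lesssim|S|^2m^{-q-1}$. Hence
\begin{equation}\label{eq:size}
|S|\gtrsim m^{1-\delta},\qquad c(S,S)\gtrsim m^{1-q-2\delta}.
\end{equation}
Let $T\subset S$ with $\theta:=|T|/|S|\le1/2$. By maximality,
$$
2c(T,S\setminus T)\ge c(S,S)\big(1-\theta^{1+\tau}-(1-\theta)^{1+\tau}\big)\ge c(S,S)\,\theta\,(1-2^{-\tau}).
$$
Since $1-2^{-\tau}\ge\tau/2$, we obtain
\begin{equation}\label{eq:expansion}
c(T,S\setminus T)\gtrapprox m^{-q}|T|.
\end{equation}
For large $i$ we have $|S|\ge2$, so \eqref{eq:expansion} applies to singletons. Thus $\deg x:=c(\{x\},S)$ satisfies
\begin{equation}\label{eq:degree}
m^{-q}\lessapprox\deg x\lesssim m^{-q}\qquad\text{for all }x\in S.
\end{equation}

Define a random step from $x\in S$ as follows. With probability $1/2$, stay at $x$, with set $\{x\}$ and weight $0$. Otherwise, sample $(u,u',G,b)$ conditioned on $u=x$ and $u'\in S$, and move to $u'$, with set $G$ and weight $b$. The positions form a lazy reversible Markov chain with stationary measure $\nu(x)=\deg x/c(S,S)$. Its conductance is
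$$
\Phi=\min_{0<\nu(T)\le1/2}\frac{c(T,S\setminus T)}{2c(T,S)}.
$$
Applying \eqref{eq:expansion} and \eqref{eq:degree} to whichever of $T$ and $S\setminus T$ has fewer elements shows that $\Phi\gtrapprox1$. By the Cheeger inequality for Markov chains \cite[Chs.~12--13]{LP}, the law after $h$ steps, from any starting point, is within $(\min\nu)^{-1}e^{-\Phi^2h/2}$ of $\nu$ in total variation. Both $(\min\nu)^{-1}$ and $L$ are bounded by powers of $m$, so some $h\lessapprox1$ makes this at most $(mL^p)^{-2}$.

Run $h$ steps from $x$. Let $R$ be the union of their sets, let the endpoint be the final position, and let $b_R$ be $\chi_{\{x\}}$ plus the sum of their weights. Then (iii) holds. The sets of consecutive steps intersect, so (i) and the first bound in (ii) follow from Lemma~\ref{le:links} and $h\lessapprox1$.

Let $\kappa_x(z)$ be the expected weight at $z$ of one step from $x$. Then
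$$
\sum_{x\in S}\kappa_x(z)\deg x\le\EE b(z)\lesssim m^{-q}.
$$
By \eqref{eq:size} and \eqref{eq:degree}, we get $\kappa_x(z)\lessapprox1$, $\sum_x\nu(x)\kappa_x(z)\lessapprox1/m$, and $\max\nu\lessapprox1/m$. Summing over the $h$ steps and using the stationarity of $\nu$ gives the rest of (ii).
\end{proof}

We can now assemble the subgraphs that give the difficult inequality in Theorem~\ref{thmA}.

\begin{theorem}\label{thm:lower}
Assume \eqref{eq:exponents}. For every large $i$ there is a finite $\Gamma\subset X$ with
$$
mL^p\lessapprox|\Gamma|\lessapprox mL^p\qquad\text{and}\qquad h^p(\Gamma)\gtrapprox1/L.
$$
\end{theorem}

\begin{proof}
Write $m=2^D$, so that $D\lessapprox1$, and set $J=\lceil L^{p-1}\rceil$. Choose independent points $x_\xi\in S$ with law $\nu$, indexed by $\xi\in\{0,1\}^D$. Given these points, sample $J$ pairs of routes for each edge $\{\xi,\xi'\}$ of the hypercube, all pairs being independent. Each pair consists of a route from $x_\xi$ and a route from $x_{\xi'}$, coupled so that their endpoints differ with probability at most $2(mL^p)^{-2}$. Such a coupling exists by Lemma~\ref{le:routes}(iii). There are $mDJ/2$ pairs. Hence, for large $i$, with probability at least $3/4$ the two endpoints agree in every pair.

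Let $\mathcal R$ be the indexed family of all the routes. We claim that, with probability at least $3/4$,
\begin{equation}\label{eq:congestion}
\sum_{R\in\mathcal R}b_R(z)\lessapprox J\qquad\text{for all }z\in F.
\end{equation}
By Lemma~\ref{le:routes}(ii), there is $B\lessapprox1$ such that
$$
b_R(z)\le BJ,\qquad\beta_x(z)\le B/2,\qquad m\sum_x\nu(x)\beta_x(z)\le B.
$$
Split $\mathcal R$ into $2D$ classes, according to the direction of the edge and the end of the edge at which the route starts. Given the points $x_\xi$, the routes in one class are independent, and at most $J$ of them belong to each $\xi$. Fix a class and $z\in F$, and let $\Sigma$ be the sum of $b_R(z)/(BJ)$ over the class. We use $e^y\le1+2y$ on $[0,1]$ twice, first conditionally on the points and then for the points themselves:
$$
\EE e^\Sigma\le\EE\exp\Big(\frac2B\sum_\xi\beta_{x_\xi}(z)\Big)\le\exp\Big(\frac{4m}B\sum_x\nu(x)\beta_x(z)\Big)\le e^4.
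$$
So $\Sigma>4+\log(8D|F|)$ has probability at most $1/(8D|F|)$. Since $\log(8D|F|)\lessapprox1$, a union bound over the classes and over $z$ proves the claim.

Fix an outcome for which \eqref{eq:congestion} holds and the endpoints agree in every pair. Each $\xi$ contributes $DJ$ routes with $b_R(x_\xi)\ge1$. By \eqref{eq:congestion}, the map $\xi\mapsto x_\xi$ has multiplicity $\lessapprox1$, so its image $S_0$ satisfies $m\lessapprox|S_0|\le m$. For each $x\in S_0$, choose a complete binary tree $T_x$ of descendants of $x$, rooted at $x$, with $L^p\le|T_x|\le3L^p$. These trees are disjoint. Define
$$
\Gamma:=\bigcup_{R\in\mathcal R}R\ \cup\bigcup_{x\in S_0}T_x.
$$
There are $mDJ$ routes, each of size $\lessapprox L$, so $|\Gamma|$ satisfies the stated bounds.

Let $f\colon\Gamma\to\R$, and let $\bar f$ be the mean of $\xi\mapsto f(x_\xi)$. By Lemma~\ref{le:routes}(i) and \eqref{eq:congestion},
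\begin{equation}\label{eq:osc}
\sum_{R\in\mathcal R}(\osc_Rf)^p\lessapprox J\|\nabla f\|_p^p.
\end{equation}
For each of the $J$ pairs $(R,R')$ of an edge $\{\xi,\xi'\}$, the common endpoint gives
$$
|f(x_\xi)-f(x_{\xi'})|\le\osc_Rf+\osc_{R'}f.
$$
Raise this to the power $p$, average over the $J$ pairs, and sum over the edges. Then \eqref{eq:osc} and Lemma~\ref{le:models}(ii) yield
\begin{equation}\label{eq:roots}
\sum_\xi|f(x_\xi)-\bar f|^p\lessapprox\|\nabla f\|_p^p.
\end{equation}
On the routes, \eqref{eq:osc} and \eqref{eq:roots} give
$$
\sum_{R\in\mathcal R}\sum_{z\in R}|f(z)-\bar f|^p
\lessapprox L\Big(\sum_{R\in\mathcal R}(\osc_Rf)^p+DJ\sum_\xi|f(x_\xi)-\bar f|^p\Big)
\lessapprox L^p\|\nabla f\|_p^p.
$$
On the trees, Lemma~\ref{le:models}(i) and \eqref{eq:roots} give
$$
\sum_{x\in S_0}\sum_{z\in T_x}|f(z)-\bar f|^p
\lesssim L^p\sum_{x\in S_0}\Big(\sum_{T_x}|\nabla f|^p+|f(x)-\bar f|^p\Big)
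\lessapprox L^p\|\nabla f\|_p^p.
$$
Therefore $\|f-f_\Gamma\|_p\le2\|f-\bar f\|_p\lessapprox L\|\nabla f\|_p$.
\end{proof}

It remains to let $q$ and $s$ approach $Q$.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $X$ now be any admissible graph. As noted in Section~2, we may replace it by the filling of an Ahlfors $s$-regular space quasisymmetric to $\partial X$, with $s\ge Q$ as close to $Q$ as we wish. Lemma~\ref{le:upper} then shows that
\begin{equation}\label{eq:upper}
\Lambda_X^p(r)\lesssim r^{1-1/p_1}\qquad\text{whenever }1\le p\le p_1<\infty\text{ and }p_1>Q.
\end{equation}
Taking $p_1=p$ gives $p_\Lambda(X)\le\max\{1,Q\}$.

Now let $1\le p<Q$, and choose $q$ and $s$ as in \eqref{eq:exponents}. By Theorem~\ref{thm:lower} and \eqref{eq:L}, for each large $m=a^i$ the filling has a subgraph $\Gamma$ with
$$
|\Gamma|\le Cm^{1+\frac{pq}{q-p}+C_0\delta},\qquad
|\Gamma|\,h^p(\Gamma)\ge C^{-1}m^{1+\frac{(p-1)q}{q-p}-C_0\delta}.
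$$
Here $C_0$ depends only on $p$ and $Q$. As $q,s\to Q$, the ratio of the second exponent to the first therefore tends to
$$
\frac{Q-p+(p-1)Q}{Q-p+pQ}=\alpha(p,Q).
$$
Given $\eps\in(0,\alpha(p,Q))$, fix $q$ and $s$ so that this ratio exceeds $\alpha(p,Q)-\eps$. For large $r$, take the largest $i$ for which the bound on $|\Gamma|$ is at most $r$. Consecutive values of $m$ have ratio $a$, so
\begin{equation}\label{eq:lower}
\Lambda^p_X(r)\gtrsim r^{\alpha(p,Q)-\eps}\qquad\text{for all large }r.
\end{equation}
Since $\alpha(p,Q)>1-1/p$, the bound $\Lambda^p_X(r)\lesssim r^{1-1/p}$ fails for every $p\in[1,Q)$. Hence $p_\Lambda(X)\ge\max\{1,Q\}$.
\end{proof}

\section{Growth exponents and regular maps}

The estimates of the previous section also give the quantitative statement and the applications to groups.

\begin{proof}[Proof of Theorem~\ref{thmB}]
The upper bound is \eqref{eq:upper} with $p_1$ close to $Q$. The lower bound for large $r$ is \eqref{eq:lower}. It extends to all $r\ge2$ after changing the constant, because $\Lambda_X^p$ is nondecreasing and $\Lambda^p_X(2)>0$.
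\end{proof}

The case $p=1$ reads as follows.

\begin{corollary}\label{cor:sep}
If $X$ is admissible and $Q=\Cdim\partial X>1$, then for every $\eps>0$ and all large $r$,
$$
r^{\frac{Q-1}{2Q-1}-\eps}\lesssim\sep_X(r)\lesssim r^{\frac{Q-1}Q+\eps}.
$$
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{corC}]
For (i), \eqref{eq:monotone} gives $p_\Lambda(H)\le p_\Lambda(G)$. If $\Cdim\partial G\ge1$, the conclusion follows from Theorem~\ref{thmA}. If $\Cdim\partial G<1$, then $\Lambda^1_G$ is bounded by \eqref{eq:upper}, and hence so is $\sep_H$. A finitely generated group with bounded separation profile is virtually free \cite{HM20}. Thus $\partial H$ is quasisymmetric to the boundary of a regular tree, which has conformal dimension $0$.

For (ii), if $\Cdim\partial G\le1$, apply \eqref{eq:upper} with $p=1$ and $p_1>1$ close to $1$. Otherwise, apply Corollary~\ref{cor:sep}.
\end{proof}

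\section{Example of a graph attaining the lower exponent}

The example is a cone over a product with an interval, of the type studied in \cite{HM25}. We do not know whether the exponent $\alpha(p,Q)$ is also attained by a hyperbolic group.

\begin{theorem}\label{thm:example}
For every $Q>1$ there is an admissible graph $X$ with $\Cdim\partial X=Q$ such that $\Lambda_X^p(r)\lesssim r^{\alpha(p,Q)}$ for all $1\le p<Q$.
\end{theorem}

\begin{proof}
Let $K=\{0,1\}^\N$ carry the ultrametric $d_K(\omega,\omega')=\frac12\,2^{-j/(Q-1)}$, where $j$ is the length of the longest common prefix. Let $Z=K\times[0,1/2]$ with the maximum metric. Then $Z$ is Ahlfors $Q$-regular, and $\Cdim Z=Q$ because the product of a compact Ahlfors regular space with an interval is minimal for conformal dimension \cite[Ch.~4]{MT}. Let $X$ be the filling of $Z$.

Let $\Gamma\subset X$ have $r$ vertices, with $r$ large, and define the real number $m\geq1$ by
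$$
r=m^{1+\frac{pQ}{Q-p}}.
$$
Embed the vertices into $K\times\R^2$, with the maximum metric, by sending $(\omega,x)\in V_n$ to $(\omega,x/m,t_n)$. Apply Lemma~\ref{le:ball} in this space, where $N_0$ does not depend on $m$. We obtain a vertex $o=(\omega_0,x_0)\in V_{n_0}$ and a radius $R$. For $R'>0$, set
$$
\Omega(R')=\{(\omega,x)\in Z:\ d_K(\omega,\omega_0)\le R',\ |x-x_0|\le2mR'\}.
$$
This set is covered by at most $Cm$ balls of $Z$ of radius $2R'$. By \eqref{eq:count},
\begin{equation}\label{eq:tube}
|V_n\cap\Omega(R')|\lesssim m(R'/t_n)^Q\qquad\text{for }t_n\le3R'.
\end{equation}
If $R<t_{n_0}/2$, all vertices in the ball $\overline B(o,R)$ of $K\times\R^2$ would lie in $V_{n_0}\cap\Omega(t_{n_0})$. This would give $r\lesssim m$, which fails for large $r$. Hence $t_{n_0}\le2R$.

For $(\omega,x)\in\Gamma\cap V_n$ with $d_K(\omega,\omega_0)\le R$ and $t_n\le3R$, define
$$
f(\omega,x)=\max\Big\{0,\min\Big\{1,2-\frac{|x-x_0|}{mR}\Big\}\Big\},
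$$
and let $f=0$ at all other vertices of $\Gamma$. Then $f=1$ on $\overline B(o,R)$ and $f=0$ outside $\overline B(o,3R)$. Thus $\|f-f_\Gamma\|_p^p\gtrsim r$.

An edge on which $f$ is nonconstant has an endpoint where $f\ne0$. That endpoint lies in $V_n\cap\Omega(R)$ for some $n$ with $t_n\le3R$. Suppose that the other endpoint violates one of the two conditions in the definition of $f$. Then $t_n\gtrsim R$. This is clear for the condition on the level. For the condition on $\omega$, the ultrametric inequality shows that the endpoints are more than $R$ apart in $Z$. By \eqref{eq:tube}, there are at most $Cm$ such edges.

Along every other edge, $f$ changes by at most $Ct_n/(mR)$. Set $\theta=m^{-p/(Q-p)}$. We use \eqref{eq:tube} for the levels with $t_n\ge\theta R$, and $|\Gamma|=r$ for the rest, to get
$$
\|\nabla f\|_p^p\lesssim m+m^{1-p}\sum_{\theta R\le t_n\le3R}\Big(\frac R{t_n}\Big)^{Q-p}+r\Big(\frac\theta m\Big)^p
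\lesssim m+m^{1-p}\theta^{p-Q}+r\Big(\frac\theta m\Big)^p=3m.
$$
Consequently, $|\Gamma|\,h^p(\Gamma)\lesssim r(m/r)^{1/p}=r^{\alpha(p,Q)}$.
\end{proof}

\end{document}
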